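\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Quantum invariants detect discs and annuli in 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact oriented 3-manifold whose vectors in the $SU(2)$
Witten--Reshetikhin--Turaev theory are non-zero. We show that these vectors
determine which curves on $\p X$ bound discs and which pairs of disjoint
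curves cobound annuli. We also show that a cobordism which acts unitarily is a
product, up to connected sum with a closed manifold.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The quantum invariants of Reshetikhin and Turaev \cite{RT} turn surfaces into
identities. If a curve on the boundary of a 3-manifold bounds a disc, its
Wilson loop acts on the state of the manifold as a constant. If two curves
cobound an annulus, their Wilson loops act on this state in the same way. The
methods of asymptotic faithfulness \cite{A,FWW} give the converse for products
$\Sigma\times[0,1]$. They do not apply to an arbitrary manifold, whose state is
a sum with large cancellations.

In this paper we prove the converse for every 3-manifold whose states do not
vanish. Thus the $SU(2)$ theory satisfies analogues of Dehn's lemma and of the
annulus theorem. It follows that the theory recognizes trivial knots in such
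manifolds, handlebodies and planar graphs, and that its unitary operators come
only from mapping classes.

Kashaev and Reshetikhin \cite{KR} encoded flat connections by colorings of
diagrams which are compatible with the quantum $R$-matrix. They asked for an
extension to general 3-manifolds and for a link with complex Chern--Simons
theory. We use a degenerate form of such colorings, in which only orders of
growth are retained (compare \cite{D}). These tropical colorings describe
embedded surfaces. We show that they control the invariants of links in all
closed 3-manifolds, whatever cancellations occur. To find annuli we also insert
a generic holonomy around an auxiliary knot.

For knots in $S^3$, a relation between surfaces and the degree of the colored
Jones polynomial was conjectured in \cite{G,KT} and checked on families, for
example in \cite{GV}. Gluing equations and normal surfaces were extracted from
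state sums in \cite{DG,L}, and Euler characteristics appear as exponents in
\cite{FK}. For $S^3$ our Theorem~\ref{knot} says that the colored Jones
polynomials detect the unknot. This was announced by Andersen (see \cite{GW}),
and a stronger statement is claimed in the preprint \cite{CC}; neither is used
here. Our concern is with general manifolds, where there is no polynomial whose
degree could be taken. The recurrences which replace the degree are of the kind
introduced in \cite{WZ,GL}. We control them with a construction of Canny and
Emiris \cite{CE}.

Section~\ref{s1} fixes conventions and states the results. In
section~\ref{s2} we define tropical colorings, and in section~\ref{s3} we turn
them into surfaces. In section~\ref{s4} we show that a $q$-hypergeometric term
satisfies a recurrence whose leading part is described by its colorings. The
main theorems are proved in section~\ref{s5}.

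\section{Quantum invariants of 3-manifolds}\label{s1}

\subsection{Links in closed manifolds}

All 3-manifolds are compact, connected and oriented. Put $x=v^{-1}$ and
$[N]=(v^N-v^{-N})/(v-v^{-1})$. Let $J$ be the invariant of a framed link in
$S^3$ whose $a$-th component is colored by the $N_a$-dimensional module over
$U_v(sl_2)$. The unknot gives $[N]$, and a positive kink multiplies $J$ by
$v^{(N^2-1)/2}$.

At \emph{level} $r\geq3$ we put $v^b=\exp(\pi ib/r)$ for $b\in\Q$. The color
$N$ is a Chebyshev polynomial in the color $2$, and the color $r$ is negligible
\cite{KM}. Hence $J$ becomes an odd $2r$-periodic function of each color.
Suppose that $Y$ is obtained by surgery on the components $a\in I$. The
remaining components form a colored link in $Y$, with invariant \cite{RT,KM}
\begin{equation}\label{wrt}
\tau_r\doteq\sum_{0<N_a<r}J\prod_{a\in I}[N_a]
\doteq\sum_{N_a\bmod 2r}J\prod_{a\in I}v^{N_a}.
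\end{equation}
Here $\doteq$ means equality up to a non-zero factor independent of the
remaining link and its colors.

\subsection{Manifolds with boundary}

We use the following standard facts \cite{T}. A closed surface $\Sigma$ has a
finite-dimensional Hilbert space $V_r(\Sigma)$. A 3-manifold $X$ has a vector
$Z_r(X)\in V_r(\p X)$, defined up to a phase, and gluing corresponds to the
scalar product.

A simple closed curve $\gamma\subset\Sigma$, framed by $\Sigma$ and colored by
$2$, defines a self-adjoint operator $\hat\gamma$. Its eigenvalues are among
$v^c+v^{-c}$, $0<c<r$. With color $N$ the curve acts on the $c$-th eigenspace
as $[Nc]/[c]$. Operators of disjoint curves commute. If $\gamma$ is essential
and $r$ is large, $\hat\gamma$ is not a scalar.

Let $p_c$ be the squared norm of the projection of $Z_r(X)$ to the $c$-th
eigenspace of $\hat\gamma$. In the double $DX$ of $X$ we have
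\begin{equation}\label{dbl}
\tau_r(DX,\gamma;N)\doteq\sum_cp_c\,\frac{[Nc]}{[c]}.
\end{equation}

\subsection{The main theorems}

\begin{thm}\label{knot}
Let $K$ be a framed knot in a closed manifold $Y$. Suppose that for infinitely
many $r$ we have $\tau_r(Y)\neq0$ and $\tau_r(Y,K;N)=[N]\,\tau_r(Y)$ for all
$N$. Then $K$ bounds an embedded disc.
\end{thm}

\begin{thm}\label{main}
Let $\mathcal P$ be an infinite set of primes $r$ with $Z_r(X)\neq0$. Let
$\gamma$ and $\delta$ be disjoint simple closed curves on $\p X$.
\begin{enumerate}
\item The following are equivalent:
\begin{itemize}
\item $\gamma$ bounds an embedded disc in $X$;
\item $\hat\gamma Z_r(X)=[2]Z_r(X)$ for all $r\in\mathcal P$;
\item the number of non-zero $p_c$ is bounded for $r\in\mathcal P$.
\end{itemize}
\item We have $\hat\gamma Z_r(X)=\hat\delta Z_r(X)$ for all $r\in\mathcal P$
if and only if $\gamma$ and $\delta$ cobound an embedded annulus in $X$ or
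both bound discs.
\end{enumerate}
\end{thm}

The condition $Z_r(X)\neq0$ holds whenever $X$ embeds in a closed manifold
with $\tau_r\neq0$, for instance in $S^3$.

\begin{thm}\label{unit}
Let $W$ be a cobordism between closed connected surfaces $\Sigma,\Sigma'$ of
positive genus. Suppose that for infinitely many primes $r$ the operator
$Z_r(W)$ is a non-zero multiple of a unitary isomorphism. Then $W$ is the
connected sum of $\Sigma\times[0,1]$ and a closed manifold.
\end{thm}

\section{Tropical colorings of diagrams}\label{s2}

\subsection{Hypergeometric terms}

Let $\F=\bigcup_n\Q(x^{1/n})$. For a variable $w$ put
$\{m\}_w=w^{-1}x^{-m}-wx^m$. Define $\{m\}_w!$ for all $m\in\Z$ by
$\{0\}_w!=1$ and $\{m\}_w!=\{m\}_w\{m-1\}_w!$. We omit $w$ when $w=1$.

Let $z=(N,\xi)$ range over a coset of $\Z^{1+d}$ in $\Z\times\Q^d$. A
\emph{term} is a function
\begin{equation}\label{term}
f(z)=\pm\,x^{Q(z)+\lambda(z)}\prod_{j=1}^s
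\bigl(\{\ell_j(z)\}_{w_j}!\bigr)^{\e_j},
\qquad \ell_j=m_j+c_j-\tfrac12,
\end{equation}
with values in $\F(w_1,\dots,w_s)$. Here $Q$ is a rational quadratic form,
$\lambda$ and $m_j$ are rational linear forms, and $c_j\in\Q$. The $\ell_j$
take integer values, and the sign is $-1$ to an integer-valued affine function.
A factor is a \emph{numerator} if $\e_j=1$ and a \emph{denominator} if
$\e_j=-1$. We always assume:
\begin{itemize}
\item[$(*)$] the forms $m_j(0,\xi)$ of the denominators have no common zero
except $\xi=0$.
\end{itemize}

\subsection{Colorings}

Let $\T$ be the set of $(m,\rho)\in\Q^2$ for which $\min(\rho,m,-m)$ is
attained at least twice. It consists of the origin and three \emph{legs}
\[
\rho=-m<0,\qquad \rho=m<0,\qquad m=0<\rho .
\]
On $\T$ we have $\rho=-|m|+\rho^+$, where $\rho^+=\max(\rho,0)$.

\begin{defin}
A \emph{coloring} of $f$ is a pair $(\zeta,\rho)\in\Q^{1+d}\times\Q^s$ with
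$(m_j(\zeta),\rho_j)\in\T$ for all $j$. Its \emph{form} and its
\emph{exponent} are
\begin{align*}
\omega(z)&=2Q(\zeta,z)+\sum_j\e_j\rho_jm_j(z),\\
\lambda(\zeta,\rho)&=\lambda(\zeta)+\sum_j\bigl(\e_jc_j\rho_j+\tfrac12\rho_j^+\bigr),
\end{align*}
where $Q(\cdot,\cdot)$ is the symmetric bilinear form with $Q(z,z)=Q(z)$. The
coloring is \emph{flat} if $\omega=0$.

A coloring $(\zeta',\rho')$ is \emph{subordinate} to $(\zeta,\rho)$ if each
$(m_j(\zeta'),\rho'_j)$ is zero or lies on the same leg as
$(m_j(\zeta),\rho_j)$. A flat coloring is \emph{rigid} if $N(\zeta)=1$ and
every subordinate flat coloring with $N(\zeta')=0$ is zero.
\end{defin}

\subsection{The term of a closed braid}

We regard the strands of a braid as holes on the horizontal middle line of a
rectangle. A positive crossing exchanges two adjacent holes counterclockwise,
so that the left one passes below the right one. Thus each crossing has a
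\emph{lower} and an \emph{upper} strand. The closed braid is framed by the
vertical direction of the rectangle. After Markov stabilizations, every framed
link has such a presentation in which each component is lower at some crossing
and upper at some crossing.

The $N$-dimensional module has a basis $e_0,\dots,e_{N-1}$ with
\[
He_i=(N-1-2i)e_i,\qquad Ee_i=[i]e_{i-1},\qquad Fe_i=[N-1-i]e_{i+1}.
\]
A positive crossing acts by the permutation composed with $\mathsf R$, where
\begin{align*}
\mathsf R&=v^{H\otimes H/2}\sum_{\ell\geq0}v^{\ell(\ell-1)/2}
\frac{(v-v^{-1})^\ell}{[\ell]!}E^\ell\otimes F^\ell,\\
\mathsf R^{-1}&=\Bigl(\sum_{\ell\geq0}v^{-\ell(\ell-1)/2}
\frac{(v^{-1}-v)^\ell}{[\ell]!}E^\ell\otimes F^\ell\Bigr)v^{-H\otimes H/2}.
\end{align*}
At crossings of either sign $E$ acts on the lower strand.

An edge of the diagram which carries $e_i$ gets the \emph{label}
$\kappa=i+\frac12$ and the \emph{weight} $h=N-2\kappa$. At a crossing of sign
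$\eta$, let $1,3$ be the incoming and outgoing lower edges, of color $N_1$. Let
$2,4$ be the incoming and outgoing upper edges, of color $N_2$. Put
\begin{gather*}
m_1=\kappa_1,\quad m_3=\kappa_3,\quad m_2=N_2-\kappa_2,\quad m_4=N_2-\kappa_4,\\
m_5=\ell=\kappa_1-\kappa_3=\kappa_4-\kappa_2,\qquad
\bar h=\tfrac12(h_1+h_3),\quad \bar h'=\tfrac12(h_2+h_4).
\end{gather*}
The matrix element of the crossing is
\begin{equation}\label{cross}
\eta^\ell x^{\eta(\ell-\bar h\bar h')/2}\,
\frac{\{m_1-\frac12\}!\,\{m_2-\frac12\}!}
{\{m_3-\frac12\}!\,\{m_4-\frac12\}!\,\{m_5\}!}
\end{equation}
times $x^{(h_3^2+h_4^2-h_1^2-h_2^2)/8}$. The latter factors cancel in the
product over all crossings.

Since $h_1+h_2=h_3+h_4$, we can assign \emph{heights} $y$ to the regions of the
diagram so that the height increases by $h$ across each edge from left to
right. Let $y_-$ and $y_+$ be the heights of the leftmost and rightmost
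regions. The quantum trace inserts the factor $x^{y_--y_+}$.

The product of this factor and of all factors \eqref{cross}, with a variable
$w_j$ inserted in each factorial, is a term $f$. Its variable $N$ is the color
of a distinguished component $K$. The vector $\xi$ consists of the other colors
and of the labels, which lie in $\frac12+\Z$ and satisfy
$\kappa_1+\kappa_2=\kappa_3+\kappa_4$. At each crossing $c_1=\dots=c_4=0$ and
$c_5=\frac12$.

\begin{lem}\label{sum}
This term satisfies $(*)$. Put $w_j=1$, first in the denominators and then in
the numerators. Then for fixed positive colors $f$ has finite support, and its
sum over the labels is $J$.
\end{lem}

\begin{proof}
If $m_3,m_4,m_5$ vanish at all crossings, then $\kappa$ is constant along each
component. It equals both $0$ and the color, which gives $(*)$.

For $w=1$ a denominator with negative argument kills $f$. So assume that these
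arguments are non-negative. Along a component the label then decreases at lower
passages but stays $\geq\frac12$ there. It increases at upper passages but
stays $\leq N_a-\frac12$ there. Both kinds of passage occur, so all labels lie
in $[\frac12,N_a-\frac12]$. The numerators are therefore regular at $w=1$, and
we recover the state sum.
\end{proof}

\section{Surfaces associated with colorings}\label{s3}

We build a surface by describing its sections by the moving rectangle. In this
section colors and labels are the coordinates of a coloring, so they may have
any sign.

\subsection{Patterns}

Cut the rectangle into vertical strips, each containing one hole. Let
$N,\kappa$ be integers, and put
\[
h=N-2\kappa,\qquad \mu=|\kappa|+|N-\kappa|=\max(|N|,|h|).
\]
A \emph{pattern} in a strip is a system of disjoint arcs consisting of
\begin{itemize}
\item $\alpha$ arcs crossing the strip above the hole and $\beta$ arcs crossing
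it below the hole;
\item $|N|$ arcs joining the hole to the vertical sides;
\item $(\mu-|N|)/2$ arcs which leave a vertical side, go round the hole, and
return to that side.
\end{itemize}
We require the number of endpoints on the right side minus the number on the
left side to be $h$. This determines the pattern. The mean of these two numbers
is $\bar y=\alpha+\beta+\mu/2$. Put
\[
p=\beta-\alpha+\tfrac12(|N-\kappa|-|\kappa|).
\]
For given $N$ and $\kappa$, the pair $(\bar y,p)$ determines $\alpha$ and
$\beta$.

The \emph{lower lasso} is an arc which has both ends on the bottom of the strip
and encloses the hole. The pattern meets it in $\mu+2\beta$ points. In the
triangle formed by the lasso and the two vertical sides, every arc joins two
different sides. Inside the lasso, every arc ends on the hole or separates the
hole from the bottom. A system with these properties is determined by $|N|$ and
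its three intersection numbers. The \emph{upper lasso} is defined in the same
way and is met in $\mu+2\alpha$ points.

If $\kappa=0$, then $\mu=|N|$ and all arcs from the hole go to one side. We can
then \emph{transfer} a crossing arc from below the hole to above it.
\begin{itemize}
\item If $N\neq0$, perform a saddle between this arc and the top arc from the
hole, along a band which passes the free side of the hole.
\item If $N=0$, sweep the arc across the hole. This creates a meridional
boundary circle.
\end{itemize}
If $N-\kappa=0$, we can transfer an arc from above to below in the same way,
with the picture rotated by a half turn. Each transfer lowers the Euler
characteristic of the surface swept out by $1$.

Let $(\kappa,\rho)\in\T$. After $\rho^+/2$ upward transfers, the lower lasso is
met in
\[
\mu+2\beta-\rho^+=\bar y+p-\rho
\]
points. Likewise, if $(N-\kappa,\rho)\in\T$, then after $\rho^+/2$ downward
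transfers the upper lasso is met in $\bar y-p-\rho$ points.

\subsection{Crossings}

Consider a crossing. Let $y_W,y_E,y_B,y_T$ be the heights of the regions to its
left, to its right, before it and after it, and let $y_c$ be their mean. Then
\begin{gather*}
y_W+y_E=2y_c+\eta\ell,\qquad y_B+y_T=2y_c-\eta\ell,\\
\bar y_1,\bar y_3=y_c\mp\tfrac12\eta\bar h',\qquad
\bar y_2,\bar y_4=y_c\pm\tfrac12\eta\bar h .
\end{gather*}
For a given coloring consider the equations
\begin{equation}\label{match}
\begin{gathered}
g=\bar y_1+p_1-\rho_1=\bar y_3+p_3-\rho_3,\qquad
g'=\bar y_2-p_2-\rho_2=\bar y_4-p_4-\rho_4,\\
g+g'=2y_c-\rho_5 .
\end{gathered}
\end{equation}
At a single crossing they determine $p_1,\dots,p_4$ up to a common additive
constant.

\begin{lem}\label{flat}
A coloring is flat if and only if the following two conditions hold.
\begin{enumerate}
\item There are numbers $p$, one for each edge, which solve \eqref{match} at
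all crossings.
\item For each component, $\sum(\rho_{\rm in}-\rho_{\rm out})=0$. The sum is
over its passages, and the summand is $\rho_1-\rho_3$ at a lower passage and
$\rho_2-\rho_4$ at an upper one.
\end{enumerate}
\end{lem}

\begin{proof}
Use the colors and the weights as coordinates. The contribution of a crossing
to $2\omega$ is
\begin{multline*}
(\rho_1-\rho_3)dN_1+(\rho_2-\rho_4)dN_2
-\eta(\bar h'd\bar h+\bar h\,d\bar h')\\
-\rho_1dh_1+\rho_3dh_3+\rho_2dh_2-\rho_4dh_4-2\rho_5\,d\ell .
\end{multline*}
Substitute a solution of \eqref{match} at this crossing, and use
$dh_3-dh_1=dh_2-dh_4=2d\ell$. We get
\[
(\rho_1-\rho_3)dN_1+(\rho_2-\rho_4)dN_2-p_1dh_1-p_2dh_2+p_3dh_3+p_4dh_4 .
\]
Now sum over the crossings. The coefficients of the colors give (2). Each edge
has received two values of $p$, one from each end. The weights range over the
1-cycles of the diagram. So the remaining part of $\omega$ vanishes exactly
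when the differences of these values form a coboundary. This means that they
can be removed by changing the constants at the crossings, which is (1).
\end{proof}

Suppose that the four edges of a crossing carry patterns satisfying
\eqref{match}. We pass from the incoming patterns to the outgoing ones in three
stages.

First, perform $\rho_1^+/2$ upward transfers on the lower strand and
$\rho_2^+/2$ downward transfers on the upper strand. The lower lasso of the
lower strand and the upper lasso of the upper strand are now met in $g$ and
$g'$ points.

Next, slide the two lassos past each other together with their contents.
Outside the lassos the two strips form a quadrilateral, whose sides are met in
$y_W,g,y_E,g'$ points. Its diagonal, the segment between the strips, is
replaced by the other diagonal. So we have to fill a tetrahedron whose pairs of
opposite edges have total intersection numbers
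\[
2y_c+\eta\ell,\qquad 2y_c-\eta\ell,\qquad 2y_c-\rho_5 .
\]
A normal curve on the boundary of a tetrahedron bounds normal triangles and
quadrilaterals exactly when the largest of these three numbers occurs at least
twice. This is the condition $(\ell,\rho_5)\in\T$. The quadrilaterals miss the
pair of edges with the smallest total, and their number is half the difference
between the largest and the smallest total. Those which miss both diagonals are
saddles, and there are $(|\ell|+\eta\ell)/2$ of them. All other discs are swept
out by an isotopy.

Finally, undo $\rho_3^+/2$ and $\rho_4^+/2$ transfers. By \eqref{match} we
arrive at the outgoing patterns.

\subsection{The surface}

\begin{prop}\label{surf}
Let $(\zeta,\rho)$ be a rigid coloring with colors $N_a$. For some $n>0$ there
is a compact surface $S$, properly embedded in the link exterior, with the
following properties.
\begin{enumerate}
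\item On the torus around the $a$-th component, $\p S$ consists of $n|N_a|$
curves parallel to the framing.
\item Every component of $S$ meets the torus around $K$.
\item $-\chi(S)\leq n\lambda(\zeta,\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
Solve \eqref{match} by Lemma~\ref{flat}. Multiply all data by $n$ so that they
become sufficiently divisible integers; until the end of the proof we use the
multiplied data. Add a large even constant to all heights. This preserves
\eqref{match} and makes all $\alpha,\beta$ as large as we wish. So every edge
carries a pattern, and all transfers are possible.

The arcs sweep out a surface in the solid torus containing the closed braid.
Their ends on the two vertical sides of the rectangle sweep out $y_-+y_+$
circles. Cap these with meridian discs of the complementary solid torus.

\emph{The boundary.} Suppose that $N_a\neq0$, and keep the $|N_a|$ endpoints on
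the hole equally spaced. We measure their counterclockwise rotation in units of
this spacing. The arcs going left are separated from those going right by an
upper gap and a lower gap. (If all arcs go to one side, both gaps are the free
side.) During a crossing the holes move without turning. We keep the lower gap
of the lower strand facing down and the upper gap of the upper strand facing
up.

To pass from the second of these positions to the first, we rotate by half the
number of right arcs minus half the number of left arcs. This equals
$\frac12\sgn(N_a)(|N_a-\kappa|-|\kappa|)$. Each transfer rotates the endpoints
by $\sgn(N_a)$. Recall that $\rho=-|m|+\rho^+$. It follows that each edge has a
reference position from which entering a crossing is a rotation by
$\frac12\sgn(N_a)\rho_{\rm in}$, while leaving a crossing is a rotation by
$-\frac12\sgn(N_a)\rho_{\rm out}$. The total rotation along the component is
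\begin{equation}\label{rot}
\tfrac12\sgn(N_a)\sum(\rho_{\rm in}-\rho_{\rm out}).
\end{equation}
It vanishes by Lemma~\ref{flat}, so the boundary curves are parallel to the
framing.

Suppose that $N_a=0$. Give a meridional circle the sign $+$ if it is created on
entering a crossing and $-$ if it is created on leaving one. The terms
$|\kappa|$ cancel edge by edge, so the signed number of circles is
$\frac12\sum(\rho_{\rm in}-\rho_{\rm out})=0$. Join circles of opposite sign in
pairs by nested annuli running along the component. We obtain a surface $S$
satisfying (1).

\emph{The Euler characteristic.} Put
\[
\Theta=\frac12\sum_{\rm crossings}
\bigl(|\ell|+\eta\ell+\rho_1^++\rho_2^++\rho_3^++\rho_4^+\bigr).
\]
This counts the saddles in the tetrahedra and the transfers, so
$\chi(S)=y_-+y_+-\Theta$. By \eqref{cross} the exponent of the coloring is
\[
y_--y_++\frac12\sum_{\rm crossings}
\Bigl(\eta\ell-\rho_5+\sum_{j=1}^5\rho_j^+\Bigr)
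=y_--y_++\Theta=-\chi(S)+2y_- .
\]
Since $y_-\geq0$, this gives (3).

\emph{The components.} Let $S'$ be a union of components of $S$. Keep only the
arcs, transfers and normal discs which lie in $S'$, and give each color the
sign it had before. They form a surface of the same kind, which satisfies
\eqref{match} for some coloring $(\zeta',\rho')$. This coloring is subordinate
to $(\zeta,\rho)$, because $S'$ contains no type of arc, transfer or
quadrilateral which is absent from $S$.

It also satisfies condition (2) of Lemma~\ref{flat}. On a component where its
color is non-zero, this follows from \eqref{rot}, since $\p S'$ is parallel to
the framing. Where its color is zero, the meridional circles of $S'$, if any,
are paired with opposite signs. Hence $(\zeta',\rho')$ is flat.

If $S'$ misses the torus around $K$, rigidity gives $(\zeta',\rho')=0$. Then
$S\setminus S'$ is a surface of the same kind with the same coloring as $S$.
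So we may delete all such components, and (1) and (3) still hold.
\end{proof}

\section{The algebra $\cA$}\label{s4}

\subsection{Difference operators}

Let $f$ be any term \eqref{term}. For $u\in\Z^{1+d}$ let $t^u$ be the shift
$z\mapsto z+u$. Let $L$ be the unit shift of $N$, and let $t_1,\dots,t_d$ be
the unit shifts of the $\xi_i$. Put $R=\F[t_i^{\pm1},w_j^{\pm1}]$. We write $M$
for multiplication by $x^{N/D}$, so that $LM=x^{1/D}ML$. Let $\cB$ be the
noetherian algebra generated by $R$, $M$ and $L^{\pm1}$. The integer $D$ will
be replaced by a multiple finitely many times.

\begin{thm}\label{rec}
For suitable $D$ and $a>0$ there is an operator
$P=\sum_{i\geq0}M^iP_i(L)\in\cB$ with $Pf=0$, such that $P_0$ is a finite,
possibly empty, product of factors
\[
L^a\mp x^{ab}\prod_it_i^{-a\xi_i}\prod_jw_j^{a\e_j\rho_j}.
\]
In each factor $((1,\xi),\rho)$ is a rigid coloring, and $b$ is a rational
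number not less than its exponent.
\end{thm}

The rest of the section proves this theorem. Let $T_i$ be multiplication by
$x^{\xi_i/D_0}$, where $D_0$ is a fixed sufficiently divisible integer dividing
$D$. Let $U_j$ be the substitution $w_j\mapsto xw_j$ followed by multiplication
by $\{1\}_{w_j}^{\e_j}$. Applied to $f$, it replaces $\ell_j$ by $\ell_j+1$.
The operators $t_i,w_j,M,L,T_i,U_j$ commute up to powers of $x$. Let $\cA$ be
the algebra spanned over $\F$ by their Laurent monomials. We have
\begin{align}
t^uf&=\pm\,x^{2Q(z,u)+Q(u)+\lambda(u)}\prod_jU_j^{m_j(u)}f,\label{r1}\\
U_j^{\e_j}f&=(q_j^{-1}-q_j)f,\qquad q_j=w_jx^{\ell_j(z)+(1+\e_j)/2}.\label{r2}
\end{align}
The \emph{basic relations} are \eqref{r1} for the $1+d$ unit vectors and
\eqref{r2} for all $j$.

A \emph{weight} is a homomorphism $\nu$ from the group of monomials to $\Q$
which vanishes on $\F^\times,t_i,w_j$ and has $\nu(x^N)=1$. We describe it by a
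triple $(\zeta,\rho,\sigma)$ with $N(\zeta)=1$:
\[
\nu(x^{\phi(z)})=\phi(\zeta)\ \text{ for linear }\phi,\qquad
\nu(U_j)=\e_j\rho_j,\qquad \nu(L)=\sigma .
\]
Call $\nu$ \emph{balanced} if in each basic relation the least weight occurs at
least twice. This means that $(\zeta,\rho)$ is a coloring and $\omega=\sigma N$.

Only finitely many $\sigma$ occur in balanced weights. Indeed, suppose that two
of them lie on the same closed leg for every $j$. Then
$\rho_jm_j(\zeta')=\rho'_jm_j(\zeta)$ for all $j$, and so
$\sigma=\omega(\zeta')=\omega'(\zeta)=\sigma'$.

\begin{lem}\label{rank}
The module $\cA f$ is torsion-free of finite rank over $R[M^{\pm1}]$.
\end{lem}

\begin{proof}
Each element of $\cA f$ is $f$ times a rational function of the $1+d+s$
variables $M,T_i,w_j$. For monomials of degree at most $k$ these functions have
the common denominator $\prod_j\prod_{|i|\leq Ck}\{\ell_j+i\}_{w_j}$, with $C$
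constant, and numerators of degree $O(k)$. So they span a space of dimension
$O(k^{1+d+s})$. The ring $R[M^{\pm1}]$ also has $1+d+s$ variables. Hence the
number of independent elements over it is bounded.

Suppose that $Gy=0$ with $0\neq G\in R[M^{\pm1}]$ and $0\neq y\in\cA f$. Fix
$N$, and put $w_j=x^{i_j}$ with $i_j\geq0$ in all denominators. For suitable
$N$ and large generic $i_j$, both $G$ and $y$ remain non-zero. Now $y$ is
supported in a translate of the cone on which $m_j(0,\xi)\geq0$ for all
denominators. By $(*)$ this cone contains no line. Power series supported in
translates of such a cone form an integral domain, so $Gy\neq0$. This is a
contradiction.
\end{proof}

Thus $\cA f$ embeds in the finite-dimensional space
$V=\F(t,w,M)\otimes_{R[M^{\pm1}]}\cA f$. The monomials act on $V$ semilinearly.

\subsection{Elimination}

The next proof adapts the resultant matrix of \cite{CE}.

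\begin{lem}\label{elim}
Some element of $\cB$ annihilates $f$ and is congruent modulo $M$ to a Laurent
polynomial in $L$ whose highest and lowest coefficients are units of $R$.
\end{lem}

\begin{proof}
Write $T^b$, $b\in\Z^{d+s}$, for the monomials in the $T_i$ and $U_j$. Each
basic relation has the form
\[
\sum_{i\in I}r_i\,x^{\alpha_iN}L^{\beta_i}T^{a_i}f=0,\qquad r_i\in R^\times ,
\]
where the index sets $I$ are disjoint. Put $\gamma_i=\alpha_i+\sigma\beta_i$.
Let $\Delta$ be the Minkowski sum of the polytopes
$\operatorname{conv}\{a_i:i\in I\}$. By $(*)$ and \eqref{r2} it has full
dimension.

Choose a rational point $o\in\Delta$ such that $o+\Z^{d+s}$ avoids the
boundaries of all Minkowski sums formed in the same way from subsets of the
sets $I$. Let $B=\{b\in\Z^{d+s}:b+o\in\Delta\}$, so that $0\in B$. For $b\in B$
let $\varphi_\sigma(b)$ be the least value of the cost $\sum\mu_i\gamma_i$
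subject to
\[
\mu_i\geq0,\qquad \sum_{i\in I}\mu_i=1\ \text{ for each }I,\qquad
\sum\mu_ia_i=b+o .
\]

Take a small rational $\sigma\neq0$, so that no balanced weight has
$\nu(L)=\sigma$. Fix $b\in B$. By linear programming duality there is a
rational covector $\pi$ such that an optimal $\mu$ is supported on the indices
which minimize $\gamma_i+\pi(a_i)$ within their set $I$. Let $F_I$ be the
convex hull of the corresponding points $a_i$. The weight defined by $\pi$ and
$\sigma$ is not balanced. Hence some $I_0$ has a single minimizing index $i$.

For another index $k\in I_0$ put $b'=b-a_i+a_k$. Then $b'\in B$, and we claim
that
\begin{equation}\label{strict}
\varphi_\sigma(b')<\varphi_\sigma(b)-\gamma_i+\gamma_k .
\end{equation}
By the choice of $o$, the point $b+o-a_i$ is interior to
$\sum_{I\neq I_0}F_I$. On this polytope the cost is affine with linear part
$-\pi$. For small $\epsilon>0$ write
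\[
b'+o=\bigl((1-\epsilon)a_k+\epsilon a_i\bigr)
+\bigl(b+o-a_i+\epsilon(a_k-a_i)\bigr).
\]
The cost of this decomposition is the right side of \eqref{strict} minus
$\epsilon(\gamma_k+\pi(a_k)-\gamma_i-\pi(a_i))$. This proves the claim.

Put $y_b=x^{\varphi_0(b)N}T^bf$, enlarging $D$ if necessary. Multiply the
relation $I_0$ on the left by $T^{b-a_i}$. It takes the form
\[
y_b=\sum_{k\neq i}r'_k\,x^{\theta_kN}L^{\beta_k-\beta_i}y_{b'},\qquad
\theta_k=\varphi_0(b)-\alpha_i+\alpha_k-\varphi_0(b'),
\]
with $r'_k\in R^\times$. For small $\sigma>0$ we have
$\varphi_\sigma(b)=\varphi_0(b)+\sigma\psi(b)$ for some function $\psi$. If
$\sigma$ is small enough, \eqref{strict} gives $\theta_k\geq0$. It also gives
$\beta_k-\beta_i>\psi(b')-\psi(b)$ whenever $\theta_k=0$.

Let $\cM=\sum_b\cB y_b$. In $\cM/M\cM$ the vector $(y_b)$ is fixed by a matrix
$C$ over the commutative ring $R[L^{\pm1}]$. By the last inequality, a product
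of entries of $C$ along a cycle contains only positive powers of $L$. Hence
$\cM/M\cM$ is annihilated by $\det(1-C)\in1+LR[L]$. Taking $\sigma<0$ gives an
annihilator in $1+L^{-1}R[L^{-1}]$. Adding a high power of $L$ times the second
to the first, we get an annihilator $G(L)$ with both extreme coefficients equal
to $1$.

The product $\prod_{0\leq i<k}G(x^{-i/D}L)$ maps $\cM$ into $M^k\cM$. The
submodules $\{y\in\cM:M^ky\in\cB y_0\}$ increase with $k$ and so stabilize.
Therefore $\cB y_0\cap M^k\cM\subset M\cB y_0$ for large $k$. This gives the
required operator for $y_0$. Since $y_0$ is $f$ times a power of $M$, it also
gives one for $f$.
\end{proof}

\subsection{Generic parameters}

Let $\K=\F(t,w)((M))$, with valuation $\operatorname{val}M=1/D$ and valuation
ring $\K^\circ$. Put $\hat V=\K\otimes V$. We use the slope decomposition of
difference modules \cite[\S14.4]{Ke}. It concerns an invertible operator $\Phi$
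on a finite-dimensional space over a complete discretely valued field, which is
semilinear for an isometric automorphism. The space is uniquely a direct sum of
$\Phi$-stable subspaces indexed by rational numbers $\nu$. Each of them has a
valuation with $\operatorname{val}\Phi y=\nu+\operatorname{val}y$.

The operators $L,T_i,U_j$ commute, so we obtain a finite decomposition
$\hat V=\bigoplus V_\nu$ indexed by weights. Enlarge $D$ so that their values
lie in $\frac1D\Z$. The monomials of weight zero act on $V_\nu$ as a bounded
group. The component $f_\nu$ of $f$ is non-zero, because $f$ generates
$\hat V$. Let $\Lambda_\nu$ be the $\K^\circ$-span of the orbit of $f_\nu$
under this group. It is a lattice, and the image $\bar f$ of $f_\nu$ in
$\Lambda_\nu/M\Lambda_\nu$ is non-zero.

\begin{lem}\label{gen}
Suppose that $\nu=(\zeta,\rho,0)$, with $\zeta=(1,\xi)$, occurs in $\hat V$.
Then $(\zeta,\rho)$ is a rigid coloring. For sufficiently divisible $a$, the
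operator $L^a$ acts on $\Lambda_\nu/M\Lambda_\nu$ as the scalar
\[
\theta_\nu=\pm\,x^{a\lambda(\zeta,\rho)}\prod_it_i^{-a\xi_i}
\prod_jw_j^{a\e_j\rho_j}.
\]
\end{lem}

\begin{proof}
A basic relation with a single term of least weight would give $\bar f=0$. So
$\nu$ is balanced and $(\zeta,\rho)$ is flat.

Let $(\zeta',\rho')$ be any subordinate flat coloring, with form $\omega'$.
Choose $a$ so that $u=a\zeta'$ is integral and all $a\rho'_j$ are even. We
reduce \eqref{r1} modulo $M\Lambda_\nu$.

If $m_j(\zeta)\neq0$, each $\{\ell_j+i\}_{w_j}$ may be replaced by its monomial
of least weight. Then $U_j^{m_j(u)}$ is replaced by
\begin{equation}\label{mono}
\pm\bigl(w_jx^{\ell_j(z)+1/2+m_j(u)/2}\bigr)^{a\e_j\rho'_j}.
\end{equation}
If $m_j(\zeta)=0$, then $m_j(u)=0$. If moreover $\rho'_j\neq0$, then
$\rho_j>0$, and \eqref{r2} gives $q_j^2\bar f=\bar f$. So we may insert the
factor $q_j^{a\e_j\rho'_j}$, which is \eqref{mono} times $x^{a\rho'_j/2}$.

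Collecting all factors, the exponent of $x$ is
$a\omega'(z)+\frac a2\omega'(u)+a\lambda(\zeta',\rho')$. Since $\omega'=0$, we
get
\begin{equation}\label{gb}
t^u\bar f=\pm\,x^{a\lambda(\zeta',\rho')}\prod_jw_j^{a\e_j\rho'_j}\,\bar f .
\end{equation}

If $N(\zeta')=0$, both sides of \eqref{gb} are multiples of $\bar f$ by
elements of $\F(t,w)$. As $t_i$ and $w_j$ are independent variables,
$(\zeta',\rho')=0$. This proves rigidity.

Now take $(\zeta',\rho')=(\zeta,\rho)$. The operator
$t^u\prod w_j^{-a\e_j\rho_j}$ commutes with $x^{-\nu(T_i)N}T_i$, with
$x^{-\nu(U_j)N}U_j$, and with $L$, $t_i$ and $w_j$. These generate the
monomials of weight zero. So by \eqref{gb} the operator acts on all of
$\Lambda_\nu/M\Lambda_\nu$ as $\pm x^{a\lambda(\zeta,\rho)}$.
\end{proof}

\subsection{Proof of Theorem \ref{rec}}

Let $\Lambda$ be the sum of the $\Lambda_\nu$ with $\nu(L)=0$, and choose $a$
common to all of them. By Lemma~\ref{gen} the product
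\[
G_k(L)=\prod_{\nu(L)=0}\ \prod_{0\leq i<k}\bigl(L^a-x^{ai/D}\theta_\nu\bigr)
\]
maps $\Lambda$ into $M^k\Lambda$. Its factors have the form required in the
theorem. It remains to find an annihilator of $f$ in $\cB$ which is congruent
to some $G_k$ modulo $M$.

Let $\hat\cB$ be the ring of Laurent polynomials in $L$ with coefficients in
$R[[M]]$. Take the operator of Lemma~\ref{elim}, and let $G(L)$ be its
reduction. It factors in $\hat\cB$ as $P''P'$, where $P'\equiv1$ and
$P''\equiv G$ modulo $M$, and $P''$ has the same range of $L$-degrees as $G$.
Indeed, the coefficients of $M^i$ in $P'$ and $P''$ are found inductively as
the quotient and the remainder of a division by $G(x^{i/D}L)$. This division is
possible because the extreme coefficients are units, and the $L$-degrees stay
bounded.

Put $y=P'f$, so that $P''y=0$. If $\nu(L)\neq0$, then $P''$ is injective on
$V_\nu$, because one of its extreme terms dominates the others. Hence
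$y\in\Lambda$. Moreover, $\cL=\hat\cB y$ is finitely generated over $R[[M]]$.

Let $\mathcal F$ be the $R[[M]]$-span of a basis of $V$. Choose
$0\neq g\in R[M]$ with $g\cL\subset\mathcal F$. Since $\Lambda$ is bounded,
$g(\cL\cap M^k\Lambda)\subset M^{k-c}\mathcal F$ for a constant $c$. The
Artin--Rees lemma for $g\cL\subset\mathcal F$ now gives
$\cL\cap M^k\Lambda\subset M\cL$ for large $k$. Thus $G_ky=MP'''y$ for some
$P'''\in\hat\cB$. The operator $(G_k-MP''')P'$ annihilates $f$ and is congruent
to $G_k$ modulo $M$.

Its finitely many coefficients in $R[[M]]$ solve a homogeneous linear system
over $R[M]$, obtained by writing the vectors $L^if$ in a basis of $V$. Since
$R[[M]]$ is flat over $R[M]$, this system has a solution in $R[M]$ with the
same reduction modulo $M$. The resulting operator $P\in\cB$ annihilates $f$ in
$V$. By Lemma~\ref{rank} it annihilates the function $f$. \qed

\section{Discs and annuli}\label{s5}

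\subsection{The recurrence at roots of unity}

Fix an infinite set of levels and a non-principal ultrafilter on it. Let $\UU$
be the corresponding ultrapower of $\mathbb C$. A non-zero polynomial has
finitely many roots, so the values $x^b=\exp(-\pi ib/r)$ define an embedding
$\F\subset\UU$.

Let $K\cup C$ be a framed link in a closed manifold $Y$, where $K$ is a knot
and $C$ is a knot or is empty. If $C$ is empty, put $F_N=\tau_r(Y,K;N)$ and
$t=1$. Otherwise choose for each level a number $t$ with $t^{2r}=1$, and put
\[
F_N=\sum_{N'\bmod 2r}t^{N'}\tau_r(Y,K\cup C;N,N').
\]
We regard $t$ and each $F_N$ as elements of $\UU$.

\begin{prop}\label{key}
Suppose that $F_N=\sum_iA_i\theta_i^N$ is a finite sum with distinct
$\theta_i\in\UU^\times$ and non-zero $A_i\in\UU$. Then for each $i$ there are
integers $a,n>0$, rational numbers $b,m$, and a properly embedded surface $S$
in the exterior of $K\cup C$ such that
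\[
\theta_i^a=\pm\,x^{ab}t^{am},\qquad b\geq-\chi(S)/n .
\]
The boundary of $S$ consists of $n$ curves parallel to the framing of $K$ and
$n|m|$ curves parallel to the framing of $C$. Every component of $S$ meets the
torus around $K$.
\end{prop}

\begin{proof}
Present the union of $K\cup C$ and a surgery link for $Y$ as a closed braid.
Apply Theorem~\ref{rec} to its term. Specialize the $w_j$ as in
Lemma~\ref{sum}, and sum the identity $Pf=0$ over the labels. The shifts of the
labels become $1$. We obtain a recurrence for $J$ which is valid when all
colors are large. It holds identically in $x$, and hence at almost all levels.

Multiply this recurrence by $t^{N'}\prod v^{N_a}$, where $a$ runs over the
surgery components, and sum over a period of each color other than $N$. The
shifts of $N'$ and $N_a$ become $t^{-1}$ and $x$. By \eqref{wrt} we get
\[
\sum_{k\geq0}x^{kN/D}P_k(L)F_N=0
\]
for large $N$. Each factor of $P_0$ now has the form $L^a\mp x^{ab}t^{am}$.
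Here $m$ is the color of $C$ in a rigid coloring $(\zeta,\rho)$, and
$b\geq\lambda(\zeta,\rho)-\sum|N_a|$.

Take the surface of Proposition~\ref{surf}. Its boundary curves on the surgery
components bound $n\sum|N_a|$ disjoint discs in $Y$. Adding these discs gives a
surface $S$ with the required boundary and with $b\geq-\chi(S)/n$.

Finally, fix $i$. Among the numbers $\theta_{i'}$ which lie in
$\theta_ix^{\Z/D}$, let $\theta$ be the one with the least power of $x$.
Distinct exponential sequences are linearly independent. The coefficient of
$\theta^N$ in the recurrence is a non-zero multiple of $P_0(\theta)$, so
$P_0(\theta)=0$. Since $\theta_i=x^{k/D}\theta$ with $k\geq0$, the assertion
for $\theta_i$ follows by increasing $b$.
\end{proof}

\subsection{Proof of Theorem \ref{knot}}

Take $C$ empty. Then $F_N$ is a non-zero multiple of $x^{-N}-x^N$.
Proposition~\ref{key} for $\theta_i=x^{-1}$ gives $b=-1$, so $\chi(S)>0$. Every
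component of $S$ has boundary, so one of them is a disc. Its boundary is
parallel to $K$. \qed

\subsection{Proof of Theorem \ref{main}}

A disc or an annulus gives the stated identities by isotopy invariance. So only
the converse implications need proof.

(1) Assume that the number of non-zero $p_c$ is bounded. Take $Y=DX$,
$K=\gamma$ and $C$ empty. By \eqref{dbl}, $F_N$ is a non-empty finite sum of
exponentials, and the set of $\theta_i=v^{\pm c}$ is closed under inversion. By
Proposition~\ref{key}, each $\theta_i$ is $x^{b_i}$ times a root of unity of
$\UU$.

At level $r$ the number $v^{\pm c}$ has order at least $r$, because $r$ is
prime. Hence $\theta_i$ has infinite order in $\UU$, and $b_i\neq0$. Replacing
$\theta_i$ by its inverse if necessary, we have $b_i<0$. So $\chi(S)>0$, and
$\gamma$ bounds a disc in $DX$. Since $DX$ retracts to $X$, the curve $\gamma$
is null-homotopic in $X$. By Dehn's lemma \cite{P} it bounds an embedded disc
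in $X$.

(2) Assume that $\hat\gamma Z_r(X)=\hat\delta Z_r(X)$. The two curves then have
the same numbers $p_c$. If the number of non-zero $p_c$ is bounded, both curves
bound discs by (1). Otherwise neither does, and we pass to a subset of
$\mathcal P$ along which this number tends to infinity.

Take $Y=DX$, $K=\gamma$ and $C=\delta$. Then
\[
\tau_r(Y,K\cup C;N,N')\doteq\sum_cp_c\,\frac{[Nc][N'c]}{[c]^2}.
\]
If $t=v^c$ and $p_c\neq0$, summation over $N'$ shows that $F_N$ is a non-zero
multiple of $t^N-t^{-N}$. The number of available values of $c$ tends to
infinity, and $\F$ is countable. By a diagonal choice we can therefore make $t$
transcendental over $\F$.

Proposition~\ref{key} for $\theta_i=t$ gives $t^a=\pm x^{ab}t^{am}$. Hence
$m=1$ and $b=0$. So $\chi(S)\geq0$, and $S$ meets the torus around $C$. No
component of $S$ is a disc, since $\gamma$ is not null-homotopic. Hence all
components have Euler characteristic zero. A component which meets the torus
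around $C$ also meets the torus around $K$, so it is an annulus joining them.

Retracting $DX$ to $X$, we see that $\gamma$ and $\delta$ cobound a singular
annulus in $X$. We may assume that it has no singularities near its boundary.
By the theorem of Shapiro and Whitehead \cite{SW}, a non-empty subset of
$\{\gamma,\delta\}$ bounds an embedded connected planar surface. Since neither
curve bounds a disc, this surface is the required annulus. \qed

\subsection{Proof of Theorem \ref{unit}}

No sphere separates $\Sigma$ from $\Sigma'$, because $Z_r(W)$ has rank greater
than one. Hence $W$ is the connected sum of an irreducible cobordism and a
closed manifold. The closed summand only rescales $Z_r(W)$, so we may assume
that $W$ is irreducible. Its boundary is incompressible, since the operator of
a compressing curve would be a scalar.

Let $X$ be the double of $W$ along $\Sigma'$. It is irreducible, its boundary
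is incompressible, and $Z_r(X)$ is a non-zero multiple of the identity of
$V_r(\Sigma)$. By Theorem~\ref{main}, the two copies of each essential simple
closed curve of $\Sigma$ cobound an annulus in $X$. This annulus is essential,
because it joins different boundary components.

If $\Sigma$ is a torus, take two curves which meet once. After removing trivial
circles of intersection, their annuli meet in one arc. The complement of a
neighborhood of the annuli and of $\p X$ is bounded by a sphere, so it is a
ball. Thus $X$ is a product.

In higher genus we use the characteristic submanifold \cite{JS,Jo}. It consists
of $I$-bundles and Seifert pieces, and it contains every essential annulus up
to isotopy. Its intersection with $\Sigma$ is an essential subsurface which
contains every essential simple closed curve up to isotopy. So this subsurface
is all of $\Sigma$. The piece containing it is an $I$-bundle, and again
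$X=\Sigma\times[0,1]$.

In both cases $\Sigma'$ is a closed incompressible surface in
$\Sigma\times[0,1]$. It is therefore parallel to the boundary
\cite[Proposition 3.1]{W}, and $W$ is a product. \qed

\subsection{Handlebodies and graphs}

\begin{cor}
Let $H$ be a handlebody with $\p H=\p X$. Suppose that $Z_r(X)$ is a non-zero
multiple of $Z_r(H)$ for infinitely many primes $r$. Then $X$ is homeomorphic,
relative to the boundary, to the connected sum of $H$ and a closed manifold. In
particular, a connected framed trivalent graph in $S^3$ which has the same
colored invariants as a planar embedding of it is isotopic to that embedding.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, the curves of a meridian system of $H$ bound discs in
$X$. These discs can be made disjoint. A neighborhood of their union with
$\p X$ is $H$ minus a ball, which proves the first claim.

The colored invariants of a graph are the coordinates of the vector of its
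exterior. So the first claim applies, with $H$ the exterior of the planar
graph. The closed summand is a summand of $S^3$ and hence is trivial. The
homeomorphism of exteriors then extends to $S^3$.
\end{proof}

\section{Conclusion}

We have shown that the discs and annuli which a 3-manifold can contain between
given boundary curves are visible in its $SU(2)$ quantum invariants. The
surfaces come from degenerate colorings of a surgery diagram. The only property
of the invariants which is used is the recurrence of Proposition~\ref{key}.

The method has clear limits. We do not show that the surfaces of
Proposition~\ref{surf} are essential. For this reason Theorem~\ref{main} says
nothing about an annulus whose two boundary curves are parallel in $\p X$. The
argument also needs a color which can vary, so it does not decide whether the
numbers $\tau_r(Y)$ alone detect the 3-sphere.

For other simple groups the $R$-matrix is a product of $q$-exponentials, so one
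can expect Theorem~\ref{rec} to be useful there too. What is missing is a
geometric description of the corresponding colorings. We expect it to involve
the degenerations of the flat $G$-connections of \cite{KR}.

\end{document}
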